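\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CZ}{\mathcal{Z}}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eins}{\mathbf{1}}
\newcommand{\fin}{\subset\!\!\!\subset}
\newcommand{\dimrok}{\dim_{\mathrm{Rok}}}
\newcommand{\cstar}{$\mathrm{C}^*$}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
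\newtheorem{nota}[theorem]{Notation}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title[Outerness vs. Rokhlin dimension 1]{Outerness vs. Rokhlin dimension 1 on $\CZ$-stable \cstar-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which actions of a countable, amenable, residually finite group on a separable, nuclear, $\CZ$-stable \cstar-algebra have finite Rokhlin dimension. They are the actions that are properly outer on all quotients and outer with respect to all traces, and each of them has Rokhlin dimension at most one. The algebra need not be simple or unital, and nothing is assumed about its traces. Without nuclearity, we show that $0$, $1$ and $\infty$ are still the only possible values. Whenever the dimension is finite, the action absorbs the trivial action on $\CZ$, and so the crossed product is $\CZ$-stable.
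\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}
\noindent
Rokhlin dimension was introduced by Hirshberg, Winter and Zacharias \cite{HWZ}, and extended to residually finite groups in \cite{SWZ}, as a freeness condition that survives the $K$-theoretic obstructions to the Rokhlin property. Two basic problems are to decide which actions have finite Rokhlin dimension, and which values occur. The model answer is due to Barlak, Enders, Matui, Szab\'o and Winter \cite[2.3]{BEMSW}: an outer $\IZ_2$-action on a unital Kirchberg algebra has Rokhlin dimension at most one. Gardella \cite{Ga1} extended this to finite groups, and Szab\'o \cite{Sz1} to amenable, residually finite groups.

For simple, unital, stably finite algebras, outerness has to be replaced by strong outerness. Following work of Liao \cite{Liao}, Gardella, Hirshberg and Vaccaro \cite[Theorem A]{GHV} obtained the bound $2$ for $\alpha\otimes\id_\CZ$, provided the algebra is nuclear and the orbits in its trace simplex have uniformly bounded size. Recently, OpenAI \cite{OA1} and Gardella \cite{Ga2} showed that equivariant $\CZ$-stability is automatic for amenable actions on simple, unital, nuclear, $\CZ$-stable algebras, and Gardella \cite[Corollary B]{Ga3} proved that in the stably finite case, strongly outer actions of amenable groups absorb the Bernoulli shift on $\CZ$. This removes the restriction on orbits. Combined with the computation for permutation actions in \cite{SWZ}, it also gives the bound $1$ for finite groups on these algebras. For automorphisms of $\CZ$, see \cite{Va}. All of these theorems concern simple algebras.

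In this paper we solve both problems without assuming simplicity. Let $G$ be countable, amenable and residually finite, and let $\alpha$ be an action of $G$ on a separable, $\CZ$-stable \cstar-algebra $A$. We show in \ref{gap} that
\[ \dimrok(\alpha)\in\{0,1,\infty\}, \]
and that finite Rokhlin dimension forces $\alpha$ to absorb $\id_\CZ$. Throughout, towers are not required to commute. With commuting towers, absorption is known under a dimension condition on the group \cite{HWZ, SWZ, Sz3}, but arbitrarily large finite values occur even on simple AF algebras \cite{HP}. If $A$ is also nuclear, our main result \ref{main} says that
\[ \dimrok(\alpha)\leq 1 \quad\Longleftrightarrow\quad \alpha~\text{is residually strongly outer.} \]
The condition on the right asks for proper outerness on quotients and for outerness in the factor representations associated with traces, bounded or not. On Kirchberg algebras it is just pointwise outerness. The bound is optimal, and neither amenability nor $\CZ$-stability can be omitted.

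The first part of the paper turns outerness into a statement about approximately central matrices over $A$. We use a convexity argument in $A^{**}$, in the tradition of Day and Connes, to reduce to factors. There we can apply either Connes' work on central triviality \cite{Co1} or excision in the style of Kishimoto \cite{Kis}. The size of the matrices is then controlled by free semicircular elements, an idea of Haagerup and Thorbj{\o}rnsen \cite{HT1}.

The second part takes place in the central sequence algebra. Its main difficulty is that the central copies of $\CZ$ need not be invariant, and that the usual route through property (SI) is not available for non-simple algebras. We first construct full elements that are orthogonal to their translates, and then assemble them greedily into large towers. Some of the devices here are borrowed. Products of commuting copies are used to shrink a remainder as in \cite{DT, KR}; see \cite{OA2} for a recent result in that direction. The averaging over F{\o}lner sets follows \cite{MS, Sz1}, and the final splitting of the unit into two elements of full spectrum follows \cite{BEMSW, SWW, SWZ}. None of the preprints from 2026 is used in the proofs.

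\section{Preliminaries}

\begin{nota} The following conventions are in force throughout.
\begin{itemize}
\item $A$ is a non-zero separable \cstar-algebra, $G$ is a countable discrete group, and $\alpha: G\curvearrowright A$ is an action.
\item An automorphism keeps its name on quotients, biduals, ultrapowers and matrices. It acts trivially on auxiliary tensor factors.
\item $F\fin M$ means that $F$ is a finite subset of $M$, and $a=_\eps b$ means $\|a-b\|\leq\eps$.
\item $\CQ$ is the universal UHF algebra, $\CZ$ is the Jiang--Su algebra, $\tau$ is the tracial state of $\CZ$, and $d_\tau$ is its dimension function.
\item $[a]$ is the class of a positive element in the Cuntz semigroup $W(\,\cdot\,)$.
\item For a fixed free ultrafilter $\omega$, we set
\[ B=F_\omega(A)=(A_\omega\cap A')/\operatorname{Ann}(A,A_\omega). \]
This algebra is unital, and multiplication defines an equivariant $*$-homomorphism $A\otimes_{\max}B\to A_\omega$, see \cite{Kir}.
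\end{itemize}
\end{nota}

\begin{defi}[see \cite{HWZ, SWZ}]
For a subgroup $H\leq G$ of finite index, $\dimrok(\alpha,H)$ is the least $d$ for which there are equivariant c.p.c.~order zero maps $\phi_0,\dots,\phi_d: C(G/H)\to B$ with $\sum_l\phi_l(\eins)=\eins$, and is $\infty$ if there is no such $d$. For residually finite $G$, one sets $\dimrok(\alpha)=\sup_H\dimrok(\alpha,H)$.
\end{defi}

An automorphism $\theta$ of $A$ is \emph{properly outer} if $\|\theta|_J-\ad u\|=2$ for every non-zero invariant ideal $J$ and every unitary multiplier $u$ of $J$. By \cite[6.6, 7.1]{OP}, this implies \emph{Kishimoto's condition}: given $F\fin A$ and $\eps>0$, every non-zero hereditary subalgebra contains a positive element $e$ of norm one with $\|eb\theta(e)\|\leq\eps$ for all $b\in F$. A factor representation $\pi$ is \emph{traceable} if $\pi(A)''$ is semifinite and $\pi(A)$ contains a non-zero positive element of finite trace.

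\begin{defi} \label{rso}
An automorphism $\theta$ of $A$ is \emph{residually strongly outer} if
\begin{itemize}
\item[(1)] it is properly outer on $A/I$ for every $\theta$-invariant ideal $I\neq A$, and
\item[(2)] there is no traceable factor representation $\pi$ with $\pi\circ\theta=\ad v\circ\pi$ for a unitary $v\in\pi(A)''$.
\end{itemize}
The action $\alpha$ is residually strongly outer if $\alpha_g$ is so for all $g\neq 1$.
\end{defi}

For simple $A$, condition (1) is outerness \cite{Kis, OP}. If $A$ is simple and unital, condition (2) concerns the GNS representations of the extremal tracial states, and one recovers strong outerness.

\begin{rem} \label{central}
We use three standard facts about $B$, see \cite{Kir, Sz2}.

\emph{Saturation.} Consider countably many conditions $\|P(x)\|\leq c$, where $P$ is a matrix of $*$-polynomials over $B$ in bounded variables $x=(x_i)$ and their $G$-translates. If any finitely many of them can be met up to arbitrarily small errors, then all can be met exactly. For scalar coefficients, solvability in $B$ is equivalent to the existence of variables in $A$, or in $A_\omega$, with $\|[x_i,a]\|\leq\eps$ and $\|P(x)a\|\leq c\|a\|+\eps$, for any $\eps>0$ and any finitely many $i$, $P$ and $a\in A$.

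\emph{Copies.} If $D\subset B$ is separable, unital and invariant, there are unital equivariant $*$-homomorphisms $D\to B$, $x\mapsto x^{(j)}$, for $j\in\IN$, whose ranges commute with each other and with any given separable set. We always let $D$ contain the elements at hand, together with witnesses for their fullness and for the Cuntz inequalities between them. Such an inequality in one copy may then be multiplied by any positive element commuting with that copy. In particular, a product of full positive elements from different copies is full.

\emph{Absorption.} $A$ is $\CZ$-stable if and only if $\CZ$ embeds unitally into $B$. The action $\alpha$ is cocycle conjugate to $\alpha\otimes\id_\CZ$ if and only if $\CZ$ embeds unitally into the fixed point algebra $B^G$.
\end{rem}

\begin{rem} \label{Zfacts}
The algebra $\CZ\cong\CZ\otimes\CZ$ is simple and has approximately inner flip, stable rank one and strict comparison. It contains every dimension drop algebra $Z_{k,k+1}$ unitally, as well as a positive contraction whose spectral measure is Lebesgue measure on $[0,1]$, see \cite{JS, Ro}. By \cite[5.1]{RW}, a unital \cstar-algebra receives a unital $*$-homomorphism from $Z_{k,k+1}$ if and only if it admits a c.p.c.~order zero map $\phi$ from $M_k$ and an element $v$ with $v^*v=\eins-\phi(\eins)$ and $\phi(e_{11})v=v$. By \cite[1.1]{DT}, the infinite tensor power of $Z_{2,3}$ contains $\CZ$ unitally. For the structure and functional calculus of order zero maps, see \cite{WZ}.
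\end{rem}

\begin{lemma} \label{cuntz}
Let $A$ be $\CZ$-stable, and fix a unital inclusion $\CZ\subset B$.
\begin{itemize}
\item[(1)] $W(B)$ is almost unperforated: $(k+1)x\leq ky$ implies $x\leq y$.
\item[(2)] $[\alpha_g(z)]=[z]$ for all $z\in\CZ_+$ and $g\in G$.
\item[(3)] If $a,b,c\in B_+$ satisfy $n[a]\leq k[b]$ and $cb=b$, then there is $u\in M_{k,n}(B)$ with $u^*u=\eins_n\otimes a$ and $cu=u$.
\item[(4)] If $f\in B_+$ is full, then every $z\in\CZ_+$ with sufficiently small $d_\tau(z)$ has the form $u^*u$ with $u\in\overline{fB}$.
\item[(5)] Let $e,r\in B_+$, where $e$ is full, $\|r\|\leq1$ and $re=0$. Put
\[ R_j=r^{(1)}\cdots r^{(j-1)}\quad\text{and}\quad y_N=\sum_{j=1}^N R_je^{(j)}. \]
The summands of $y_N$ are pairwise orthogonal, and for each $n$ we have $n[R_{N+1}]\leq[y_N]$ once $N$ is large.
\end{itemize}
\end{lemma}
\begin{proof}
(1) The inclusion of a separable subalgebra $D\subset B$ factors through $D\otimes\CZ$, whose Cuntz semigroup is almost unperforated by \cite{Ro}.

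(2) Any two unital embeddings of $\CZ$ into $B$ commute with a common third one. Since the flip is approximately inner, they are approximately unitarily equivalent.

(3) For $\eps>0$, there is $u$ with entries in $\overline{bB}$ and $u^*u=\eins_n\otimes(a-\eps)_+$. Apply saturation.

(4) Choose $\delta>0$ and $m$ with $[\eins]\leq m[(f-\delta)_+]$. If $(m+1)d_\tau(z)<1$, then $(m+1)[z]\leq[\eins]$, so $[z]\leq[(f-\delta)_+]$ by (1). Use (3) with $c=\min(f/\delta,1)$.

(5) Orthogonality follows from $re=0$. If $[\eins]\leq m[e]$, then $[R_{N+1}]\leq[R_j]\leq m[R_je^{(j)}]$ for $j\leq N$. Hence $N[R_{N+1}]\leq m[y_N]$, and (1) applies for $N\geq n(m+1)$.
\end{proof}

\section{Outer automorphisms of nuclear \cstar-algebras}
\noindent
This section translates \ref{rso} into an approximation property. It makes no use of $\CZ$-stability. For finite tuples $\xi,\zeta$ of equal length in $A$, write
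\[ \la\xi,\zeta\ra_c=\sum_i\xi_i^*\zeta_i,\qquad \la\xi,\zeta\ra_r=\sum_i\xi_i\zeta_i^*, \]
and let $\|\xi\|^2$ be the larger of $\|\la\xi,\xi\ra_c\|$ and $\|\la\xi,\xi\ra_r\|$. Automorphisms and commutators are applied entrywise.

\begin{defi} \label{O}
An automorphism $\theta$ of $A$ has \emph{property} (O) if for all $F\fin A$ and $\eps>0$, there is a tuple $\xi$ with $\|\xi\|\leq 1$ such that for all $a\in F$,
\[ \|[\xi,a]\|\leq\eps,\qquad \la\xi,\xi\ra_c\,a=_\eps a,\qquad \la\xi,\theta(\xi)\ra_c=_\eps 0,\qquad \la\xi,\theta(\xi)\ra_r=_\eps 0. \]
\end{defi}

No bound on the length of $\xi$ is imposed.

\begin{lemma} \label{necessary}
An automorphism $\theta$ with property {\rm (O)} is residually strongly outer.
\end{lemma}
\begin{proof}
Take tuples $\xi^n$ as in \ref{O} for an increasing sequence of finite sets with dense union and for $\eps=1/n$. In any representation of $A$, which we suppress from the notation, put $\Theta_n(y)=\sum_i(\xi^n_i)^*y\,\xi^n_i$. If a unitary $v$ implements $\theta$, then for all $b\in A$ we have, in norm,
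\[ \Theta_n(b)\to b\quad\text{and}\quad \Theta_n(bv)=\sum_i(\xi_i^n)^*b\,\theta(\xi_i^n)v\to0. \]

Suppose that $\|\theta|_J-\ad u\|<2$ for a non-zero invariant ideal $J$ of $A/I$. By \cite[Lemma 5, Theorem 7]{KaRi}, the automorphism $\ad u^*\circ\theta|_J$ is implemented by a unitary $w\in J^{**}$ with $\re w\geq c$ for some constant $c>0$. Then $v=uw$ implements $\theta$ on the image of $A$ in $J^{**}$. For $0\neq b\in J_+$, we have $bwb=bu^*\theta(b)v\in Jv$, so $\Theta_n(bwb)\to0$. This contradicts $\re\Theta_n(bwb)\geq c\,\Theta_n(b^2)\to cb^2$.

Now suppose that $v\in M=\pi(A)''$ implements $\theta$ in a traceable factor representation $\pi$. The maps $\Theta_n$ are completely positive and contractive, and they decrease the trace because $\la\xi^n,\xi^n\ra_r\leq\eins$. So they are contractions on $L^2(M)$. The non-zero $\pi(A)$-bimodule $\pi(A)\cap L^2(M)$ is dense in $L^2(M)$, as $M$ is a factor. Thus $\Theta_n\to\id$ in the weak operator topology on $L^2(M)$. For $0\neq b\in\pi(A)\cap L^2(M)$, this contradicts $\Theta_n(bv)\to0$.
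\end{proof}

For the converse, fix $\theta$ and a finite set $F\subset A$ of self-adjoint elements. For $x\in A^{**}$, put
\[ q(x)=\Bigl(x^*x,\ xx^*,\ \sum_{a\in F}\bigl([x,a]^*[x,a]+[x,a][x,a]^*\bigr),\ x^*\theta(x),\ x\theta(x)^*\Bigr). \]
For a $\theta$-invariant subalgebra $E\subset A^{**}$, let $\CK(E)$ be the convex cone generated by the $q(x)$ with $x\in E$ and the $(0,b,0,0,0)$ with $b\in E_+$. We abbreviate $\hat e=(e,e,0,0,0)$.

\begin{lemma} \label{factor}
Let $A$ be nuclear and $\theta$ residually strongly outer. Let $z\in A^{**}$ be minimal among the non-zero $\theta$-invariant central projections, and suppose that $M=zA^{**}$ has separable predual. Then $\hat z$ lies in the weak$^*$ closure of $\CK(M)$.
\end{lemma}
\begin{proof}
We work in $M$, with unit $\eins=z$, and put $\bar A=zA$. There are three cases.

\emph{$M$ is not a factor.} For a central projection $p$, the projections $p-p\theta(p)$ and $p-p\theta^{-1}(p)$ are orthogonal to their images under $\theta$, and both vanish only if $\theta(p)=p$. Since $\theta$ is ergodic on the non-trivial centre, every non-zero central projection therefore dominates a non-zero central projection $p$ with $p\theta(p)=0$. A maximal orthogonal family of such projections sums to $\eins$, and $q(p)=\hat p$ for each of them.

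\emph{$M$ is a factor and $A\to M$ is traceable.} By \ref{rso}(2), $\theta$ is outer on $M$. So $M$ is an injective factor of type II, and it is hyperfinite by \cite{Co2}. On such a factor, an outer automorphism is not centrally trivial, and hence acts properly outerly on the asymptotic centralizer $M_\omega$; see \cite{Co1} or \cite[Chapters XIV, XVII]{Tak}. By \cite[1.2.1]{Co1} and a maximality argument, for each $\eps>0$ there are projections $p_i\in M_\omega$ with $\sum_ip_i=\eins$ and $\|p_i\theta(p_i)\|\leq\eps$. Every partial sum of $\sum_ip_i\theta(p_i)$ then has norm at most $\eps$. Represent finitely many $p_i$ by bounded centralizing sequences $(p_{i,n})_n$. The weak$^*$ limit of $\sum_iq(p_{i,n})$ along $\omega$ is a scalar vector $(t,t,0,s,s)$ with $|s|\leq\eps$, where $t$ is the trace of the finite sum $\sum_i p_i$. We can take $t$ arbitrarily close to $1$.

\emph{$M$ is a factor and $A\to M$ is not traceable.} For $e\in\bar A_+$ of norm one and $0<\delta<1$, the spectral projection $\chi_{(1-\delta,1]}(e)$ is now infinite in $M$. So it dominates the ranges of a sequence of isometries with pairwise orthogonal ranges.

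Fix a positive contraction $e_0\in\bar A$ and put $F'=\{\eins\}\cup\{a,a^2: a\in F\}$. The identity of $\bar A$ is approximated by completely positive maps factoring through matrix algebras. By the Krein--Milman theorem and Kadison transitivity, the map $c\mapsto e_0ce_0$ can thus be approximated in norm on $F'$ by a finite sum of maps
\[ c\mapsto\sum_{i,j}\rho(b_i^*cb_j)\,m_i^*m_j, \tag{$\star$} \]
where $\rho$ is a pure state of $\bar A$ and $b_i,m_i\in\bar A$.

Consider one such map. By \cite[2.2]{AAP}, there is $e\in\bar A_+$ of norm one with $eb_i^*cb_je$ close to $\rho(b_i^*cb_j)e^2$ for $c\in F'$. For small $\delta>0$, apply Kishimoto's condition in $\bar A$ to the hereditary subalgebra generated by $(e-1+\delta)_+$. We get a positive $e'$ of norm one in it such that all $e'b_i^*\theta(b_j)\theta(e')$ are small. Take isometries $s_n\in M$ with orthogonal ranges under $\chi_{(1-\delta,1]}(e')$. Then $es_n=_\delta s_n$ and $e's_n=_\delta s_n$. Put
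\[ x_n=\sum_i b_is_nm_i. \]
With errors that are uniform in $n$ and as small as we wish, $x_n^*cx_n$ agrees with $(\star)$ on $F'$, and $x_n^*\theta(x_n)$ agrees with $0$. Moreover $x_n^*\to0$ strongly, so $x_nx_n^*$, $x_n\theta(x_n)^*$ and $[x_n,a][x_n,a]^*$ tend to zero weak$^*$. Now sum over the maps $(\star)$ and use
\[ [x,a]^*[x,a]=ax^*xa-ax^*ax-x^*axa+x^*a^2x. \]
It follows that the weak$^*$ closure of $\CK(M)$ contains
\[ \Bigl(e_0^2,\ \eins,\ \sum_{a\in F}[e_0,a]^*[e_0,a],\ 0,\ 0\Bigr). \]
It remains to let $e_0$ run through an approximate unit.
\end{proof}

\begin{prop} \label{sufficient}
If $A$ is nuclear, then every residually strongly outer automorphism $\theta$ has property {\rm (O)}.
\end{prop}
\begin{proof}
We may assume that $F$ consists of self-adjoint elements. Let $\mathcal E$ be the convex set of positive contractions $e\in A$ with $ea=_\eps a$ for $a\in F$. It suffices to show that $\CK(A)$ has norm distance zero from $\{\hat e:e\in\mathcal E\}$, since a small rescaling then gives a tuple as in \ref{O}, for $2\eps$.

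Suppose not. The Hahn--Banach theorem yields $\ell=\re(\phi_1,\dots,\phi_5)$, with $\phi_k\in A^*$, such that $\ell\leq0$ on $\CK(A)$ and $\inf_{e\in\mathcal E}\ell(\hat e)>0$. In particular, $\ell(\hat\eins)>0$, where $\eins\in A^{**}$. The quintuples with $\sum_k\|\phi_k\|\leq1$ and $\ell\leq0$ on $\CK(A)$ form a compact, convex, metrizable set. On it, $\ell\mapsto\ell(\hat\eins)$ is a bounded pointwise limit of a sequence of continuous affine functions. By Choquet's theorem, we may therefore assume that $\ell$ is an extreme point.

By Kaplansky's density theorem, $\ell\leq0$ on $\CK(A^{**})$. If $p\in A^{**}$ is an invariant central projection, then $q(px)=pq(x)$. So $\ell(p\,\cdot)$ and $\ell((\eins-p)\,\cdot)$ are also non-positive on this cone. Their norms add up to that of $\ell$, so one of them vanishes by extremality. Hence the smallest invariant central projection $z$ supporting all $\phi_k$ is minimal. The algebra $zA^{**}$ has separable predual, since $z$ is the central support of the countably many functionals $\phi_k\circ\theta^n$. Now \ref{factor} gives $\ell(\hat\eins)=\ell(\hat z)\leq0$, a contradiction.
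\end{proof}

We next trade the uncontrolled length of the tuples for matrices whose ratio of rows to columns is fixed.

\begin{prop} \label{matrices}
Let $A$ be nuclear, $\alpha$ residually strongly outer, and $\theta=\alpha_g$ with $g\neq1$. There is $L\in\IN$ with the following property. For all $F\fin A$ and $\eps>0$, there are $n\in\IN$ and a contraction $x\in M_{Ln,n}(A)$ such that
\[ \|[x,a]\|\leq\eps,\quad \|(x^*x-\eins)a\|\leq\eps,\quad \|x^*\theta(x)a\|\leq\eps\qquad\text{for all}~a\in F. \]
\end{prop}
\begin{proof}
First, one tuple can serve in \ref{O} for finitely many $\alpha_h$ with $h\neq1$ at once. Indeed, given tuples $\xi,\xi'$ of norm at most one, the tuple $\xi''=(\xi_i\xi'_j)_{i,j}$ satisfies $\|\xi''\|\leq1$ and $\|[\xi'',a]\|\leq\|[\xi,a]\|+\|[\xi',a]\|$. If $\xi'$ is chosen sufficiently central after $\xi$, then $\la\xi'',\alpha_h(\xi'')\ra$ is close to $\la\xi,\alpha_h(\xi)\ra\la\xi',\alpha_h(\xi')\ra$, for both inner products and any finitely many $h\in G$. So the claim follows from \ref{sufficient} by induction.

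If $g$ has finite order, let $d$ be that order and put $m=1$. Otherwise let $d=2$ and let $m$ be large. Take a tuple $\xi$ for $\theta,\dots,\theta^{dm-1}$, with a large finite set and a tolerance much smaller than $1/m$, and put
\[ \zeta=m^{-1/2}\sum_{i=0}^{m-1}\theta^{di}(\xi). \]
The summands are almost orthogonal for both inner products, so $\|\zeta\|\leq2$. To any prescribed accuracy, $\zeta$ is central, $\la\zeta,\zeta\ra_c$ acts as a unit, $\theta^d(\zeta)=\zeta$, and $\la\zeta,\theta^j(\zeta)\ra_c=0$ for $0<j<d$.

Fix $L>(12d)^2$. Let $\ell_{il}$ be free creation operators on a full Fock space, where $i$ indexes the entries of $\zeta$ and $1\leq l\leq L$. Let $\CS$ be the unital \cstar-algebra generated by the semicircular elements $\ell_{il}+\ell_{il}^*$. For any tuple $\eta$ of the same length as $\zeta$, consider the column
\[ T(\eta)=L^{-1/2}\Bigl(\sum_i\eta_i\otimes(\ell_{il}+\ell_{il}^*)\Bigr)_{l=1}^L\in M_{L,1}(A\otimes\CS). \]
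Split it as $T'(\eta)+T''(\eta)$ into creation and annihilation parts. The Toeplitz--Cuntz relations give
\[ T'(\eta)^*T'(\eta')=\la\eta,\eta'\ra_c\otimes\eins,\qquad \|T''(\eta)\|^2=L^{-1}\|\la\eta,\eta\ra_r\|. \]
Consequently $\|T(\eta)\|\leq2\|\eta\|$ and
\[ \|T(\eta)^*T(\eta')-\la\eta,\eta'\ra_c\otimes\eins\|\leq3L^{-1/2}\|\eta\|\|\eta'\|. \]
Also $T(\theta(\eta))=\theta(T(\eta))$ and $T([\eta,a])=[T(\eta),a\otimes\eins]$.

By \cite[Theorem A]{HT2}, $\CS$ embeds unitally into $\prod_nM_n/\bigoplus_nM_n$, and so it maps unitally to $\CQ_\omega\cap\CQ'$. Since $A$ is nuclear, this induces an equivariant $*$-homomorphism $A\otimes\CS\to(A\otimes\CQ)_\omega\cap(\eins\otimes\CQ)'$ that is the identity on $A$. Applying saturation to the images of the columns $T(\zeta)$, we obtain $X\in M_{L,1}(F_\omega(A\otimes\CQ))$ with
\[ \theta^d(X)=X\quad\text{and}\quad \|X^*\theta^j(X)-\delta_{j0}\eins\|\leq12L^{-1/2}\quad\text{for}~0\leq j<d. \]
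The matrix $Y=(X,\theta(X),\dots,\theta^{d-1}(X))$ satisfies $\|Y^*Y-\eins_d\|<1$, and $\theta(Y)=Y\sigma$ for a cyclic permutation matrix $\sigma$. The isometry $Y(Y^*Y)^{-1/2}$ obeys the same covariance relation. So its first column $X'$ satisfies $X'^*X'=\eins$ and $X'^*\theta(X')=0$. Lift $X'$ to a sequence of contractions over algebras of the form $A\otimes M_n$. A suitable term is the required $x$.
\end{proof}

\section{Wandering elements in the central sequence algebra}
\noindent
Throughout this section, $A$ is $\CZ$-stable and $\CZ\subset B$ is fixed. We show that finite Rokhlin dimension and, in the nuclear case, outerness both lead to the following condition.

\begin{defi} \label{W}
The action $\alpha$ has \emph{full wandering elements} if for every $g\neq1$, there is a full $f\in B_+$ with $f\alpha_g(f)=0$.
\end{defi}

By multiplying such elements from different copies, one then gets for each $S\fin G$ a full $f\in B_+$ whose translates $\alpha_g(f)$, $g\in S$, are pairwise orthogonal.

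\begin{lemma} \label{pairs}
Let $\theta=\alpha_g$ for some $g\in G$, and let $I$ be a finite set. There are full elements $b_i\in B_+$, $i\in I$, with $b_ib_j=b_i\theta(b_j)=0$ whenever $i\neq j$.
\end{lemma}
\begin{proof}
Choose non-zero orthogonal $c,c'\in\CZ_+$. These are full in $B$. Reserve a separate copy for each triple $(i,j,\gamma)$ with $i\neq j$ and $\gamma\in\{\id,\theta\}$. Each $b_k$ will be a product with one factor from every copy. In the copy belonging to $(i,j,\gamma)$, the factor of $b_i$ is $\gamma(c)$, that of $b_j$ is $c'$, and all other factors are $\eins$. Then $b_i\gamma(b_j)$ contains a copy of $\gamma(cc')=0$ as a factor.
\end{proof}

\begin{cor} \label{finitedim}
If $G$ is residually finite and $\dimrok(\alpha)<\infty$, then $\alpha$ has full wandering elements.
\end{cor}
\begin{proof}
Let $g\neq1$ and $\theta=\alpha_g$. The towers for a normal subgroup of finite index not containing $g$ give finitely many $f_i\in B_+$ with $\sum_if_i=\eins$ and $f_i\theta(f_i)=0$. Take $b_i$ as in \ref{pairs}, in a copy commuting with all translates of the $f_i$. Then $f=\sum_if_ib_i$ satisfies $f\theta(f)=0$, and the ideal it generates contains every $f_i$.
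\end{proof}

To use \ref{matrices}, we must replace the matrix algebra there, on which $\theta$ acts trivially, by something inside $B$. The next notion is a sufficient substitute for invariant matrix units.

\begin{defi}
Let $\theta=\alpha_g$. An \emph{$(n,\eps)$-frame with source} $e\in B_+$ is a row $(w_1,\dots,w_n)$ over $B$ with $w_i^*w_j=\delta_{ij}e$, whose polar decompositions $w_i=V_ie^{1/2}$ in $B^{**}$ satisfy
\[ V_i^*\theta(V_j)=0\quad\text{and}\quad V_i^*\theta(V_i)=_\eps V_j^*\theta(V_j)\qquad\text{for}~i\neq j. \]
\end{defi}

\begin{lemma} \label{frames}
For all $n\in\IN$ and $\eps>0$, there is an $(n,\eps)$-frame whose source $e$ satisfies $[\eins]\leq6n[e]$.
\end{lemma}
\begin{proof}
\emph{Step 1: a frame with full source.} For large $k$, put $I=\IZ_n^k$ and define $c:I\times I\to\IZ_n$ by
\[ c(a,b)=a_1+a_2b_2+\dots+a_kb_k. \]
Every fibre of $c$ has $|I|^2/n$ elements. For a non-trivial character $\chi$ of $\IZ_n$, the matrix $(\chi(st))_{s,t\in\IZ_n}$ has norm $n/\sqrt{\operatorname{ord}\chi}\leq n/\sqrt2$. Taking tensor products, we see that the $I\times I$ matrix $\chi\circ c$ has norm at most $2^{-(k-1)/2}|I|$. For $i\in\IZ_n$, let $E^i$ be the $I\times I$ matrix with entries $n\delta_{i,c(a,b)}-1$. Since $E^i=\sum_{\chi\neq1}\overline{\chi(i)}\,\chi\circ c$, we can fix $k$ so that $\|E^i\|\leq\eps|I|/2$ for all $i$.

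By \ref{pairs} and \ref{cuntz}(4), there are $u_a\in B$, $a\in I$, and $0\neq z_0\in\CZ_+$ with $u_a^*u_b=\delta_{ab}z_0$ and $u_a^*\theta(u_b)=0$ for $a\neq b$. Write $u_a=U_az_0^{1/2}$ in polar form and put $t_a=U_a^*\theta(U_a)$. Using two copies, extended normally to the biduals, define
\[ w_i=\frac{\sqrt n}{|I|}\sum_{c(a,b)=i}u_a^{(1)}u_b^{(2)},\qquad i\in\IZ_n. \]
Then $w_i^*w_j=\delta_{ij}z_0^{(1)}z_0^{(2)}$, and this source is full. The polar parts $V_i$ are given by the same formula with $U$ in place of $u$. Hence $V_i^*\theta(V_j)=0$ for $i\neq j$, and
\[ V_i^*\theta(V_i)=\frac1{|I|^2}\sum_{a,b}t_a^{(1)}t_b^{(2)}+\frac1{|I|^2}\sum_{a,b}E^i_{ab}\,t_a^{(1)}t_b^{(2)}. \]
The first term does not depend on $i$. The second is the product of a row, the matrix $E^i$ and a column, and has norm at most $\|E^i\|/|I|\leq\eps/2$. So we have an $(n,\eps)$-frame.

\emph{Step 2: a source in $\CZ$.} If $(w_i)$ is an $(n,\eps)$-frame with source $e$ and $u\in\overline{eB}$, then $(V_iu)$ is one with source $u^*u$. By \ref{cuntz}(4), we may thus assume that the source is a non-zero element $z\in\CZ_+$.

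\emph{Step 3: enlarging the source.} Put $p_0=\sum_iw_iw_i^*$ and
\[ p=z+p_0+\theta(p_0)+\theta^{-1}(p_0). \]
By \ref{cuntz}(2) and strict comparison in $\CZ$, we have $[p]\leq4n[z]\leq5n[(z-\delta)_+]$ for some $\delta>0$. Put $z'=\min(z/\delta,1)$. For every $\mu>0$, \ref{cuntz}(3) gives $u\in M_{5n,1}(B)$ with $z'u=u$ and $u^*u=\min(p/\mu,1)$. By saturation, there is a contraction $u$ with $z'u=u$ and $u^*up=p$. Thus $r=\eins-u^*u$ is a positive contraction with
\[ rp=0\quad\text{and}\quad[\eins]\leq[r]+5n[z]. \]
Form $R_j$ and $y_N$ from $z$ and $r$ as in \ref{cuntz}(5), with $[R_{N+1}]\leq[y_N]$. Summing the inequalities $[R_j]\leq[R_{j+1}]+5n[R_jz^{(j)}]$ telescopically gives $[\eins]\leq(5n+1)[y_N]$. Define
\[ \tilde w_i=\sum_{j=1}^NR_jw_i^{(j)}. \]
As $r$ annihilates $p_0$, $\theta(p_0)$ and $\theta^{-1}(p_0)$, terms with different $j$ contribute nothing to $\tilde w_i^*\tilde w_{i'}$ or to $\tilde w_i^*\theta(\tilde w_{i'})$. So $\tilde w_i^*\tilde w_{i'}=\delta_{ii'}e$, where $e=\sum_jR_j^2z^{(j)}$ has the same Cuntz class as $y_N$. If $P_j$ is the support projection of $R_j$, the polar parts are $\tilde V_i=\sum_jP_jV_i^{(j)}$, and
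\[ \tilde V_i^*\theta(\tilde V_{i'})=\sum_jP_j\theta(P_j)\bigl(V_i^*\theta(V_{i'})\bigr)^{(j)}. \]
The $j$-th summand is supported on the left by the support of $R_jz^{(j)}$, and on the right by its image under $\theta$. These supports are orthogonal for different $j$. Hence the errors do not add up, and $(\tilde w_i)$ is again an $(n,\eps)$-frame.
\end{proof}

\begin{prop} \label{wandering}
If $A$ is nuclear and $\alpha$ is residually strongly outer, then $\alpha$ has full wandering elements.
\end{prop}
\begin{proof}
Let $\theta=\alpha_g$ with $g\neq1$, and let $L$ be as in \ref{matrices}. Given $\eps>0$ and a finite set $F\subset A$ of contractions, take $x\in M_{Ln,n}(A)$ as there. By \ref{frames}, choose an $(Ln,\eps)$-frame $w$ whose source satisfies $[\eins]\leq6Ln[e]$, and let $V$ be the row of its polar parts. There are columns $v_1,\dots,v_{6L}\in M_{n,1}(B)$ such that the columns $c_l=e^{1/2}v_l$ satisfy $\sum_lc_l^*c_l=\eins$. Put
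\[ y_l=wxv_l=Vxc_l\in A\otimes B\subset A\otimes B^{**}. \]
These are contractions, and $\sum_ly_l^*y_l=\sum_lc_l^*x^*xc_l$. The matrix $V^*\theta(V)$ is within $\eps$ of $t\cdot\eins_{Ln}$ for a contraction $t\in B^{**}$, and $t$ commutes with the entries of $x$. Therefore, for $a\in F$ and all $l,l'$,
\[ \|[y_l,a]\|\leq\eps,\qquad\Bigl\|\Bigl(\sum_ly_l^*y_l-\eins\Bigr)a\Bigr\|\leq\eps,\qquad\|y_l^*\theta(y_{l'})a\|\leq2\eps. \]
Map these elements to $A_\omega$. Their number $6L$ does not depend on $F$ or $\eps$. So saturation gives $y_1,\dots,y_{6L}\in B$ with $\sum_ly_l^*y_l=\eins$ and $y_l^*\theta(y_{l'})=0$. Now $f=\sum_ly_ly_l^*$ is full and $f\theta(f)=0$.
\end{proof}

\section{The Rokhlin dimension of actions on $\CZ$-stable \cstar-algebras}
\noindent
From full wandering elements we first build one tower with a very small remainder. This is the only place where $G$ needs to be amenable. Afterwards we absorb the remainder at the cost of a second tower.

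\begin{lemma} \label{tower}
Let $G$ be amenable and $A$ be $\CZ$-stable, and suppose that $\alpha$ has full wandering elements. Let $H\leq G$ have finite index, and let $G$ act on $C(G/H,M_2)$ by translation. Then there are an equivariant c.p.c.~order zero map $\Phi:C(G/H,M_2)\to B$ and elements $v_1,v_2,\ldots\in B^G$ such that
\[ v_i^*v_j=\delta_{ij}(\eins-\Phi(\eins))\quad\text{and}\quad\Phi(e_{11})v_i=v_i. \tag{$\star\star$} \]
Here $e_{11}$ is regarded as a constant function.
\end{lemma}
\begin{proof}
We first look for $\Phi$ and $v_i\in B$, without invariance of the $v_i$. Let $K\fin G$ be symmetric with $1\in K$, let $n\in\IN$, and let $m>12n$. By saturation, it is enough to find a c.p.c.~order zero map $\Phi$ that is $K$-equivariant up to $13/m$ on contractions, together with $v_1,\dots,v_n\in B$ satisfying $(\star\star)$.

\emph{Step 1: a small tower.} Choose a non-empty $S_0\fin G$ such that $S=K^mS_0$ satisfies $|S\setminus S_0|\leq|S_0|/m$. Put $\eta=\frac1m\sum_{i=0}^{m-1}\chi_{K^iS_0}$. This function equals $1$ on $S_0$, its $K$-translates are supported in $S$, and $|\eta(sg)-\eta(g)|\leq1/m$ for $s\in K$. Take a full $f\in B_+$ whose translates over $S$ are pairwise orthogonal.

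There are a c.p.c.~order zero map $\psi_0:M_2\to\CZ$ and $0\neq z\in\CZ_+$, with $d_\tau(z)$ arbitrarily small, such that
\[ \psi_0(e_{11})z=z,\quad d_\tau(\psi_0(\eins))\leq3d_\tau(z),\quad d_\tau(\psi_0(\eins)-\psi_0(\eins)^2)\leq d_\tau(z)/m. \]
To see this, tensor any non-zero c.p.c.~order zero map $M_2\to\CZ$ with a positive contraction having Lebesgue spectral measure. This gives a map $\phi$ into $\CZ\otimes\CZ\cong\CZ$ for which the spectral measure of $\phi(\eins)$ has no atoms in $(0,1]$. Take $t$ slightly below $\|\phi(\eins)\|$, and let $z=(\phi(e_{11})-t)_+$. Let $\psi_0$ be obtained from $\phi$ by functional calculus with a function that is $1$ on $[t,1]$ and $0$ on $[0,t']$, where $t'<t$ is very close to $t$.

By \ref{cuntz}(4), $\psi_0(\eins)=u^*u$ with $u\in\overline{fB}$. Conjugating $\psi_0$ and $z$ by the polar part of $u$ gives $\psi:M_2\to\overline{fBf}$ and $z'\in\overline{fBf}$, and does not change Cuntz classes. Define
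\[ \Psi(\xi)=\sum_{g\in S}\eta(g)\,\alpha_g\bigl(\psi(\xi(gH))\bigr),\qquad \xi\in C(G/H,M_2). \]
This is an orthogonal sum. So $\Psi$ is c.p.c.~order zero, and it is $K$-equivariant up to $1/m$. Put
\[ p=\Psi(\eins),\qquad b=p-p^2,\qquad e=\sum_{g\in S_0}\alpha_g(z'). \]
Then $e$ is full, $\Psi(e_{11})e=e$ and $pe=e$. By \ref{cuntz}(2), we have $[e]=|S_0|[z]$ and
\[ [b]\leq|S\setminus S_0|\,[\psi_0(\eins)]+|S_0|\,[\psi_0(\eins)-\psi_0(\eins)^2]. \]
The right side comes from $\CZ$ and has dimension at most $4|S_0|d_\tau(z)/m$. As $m>12n$, strict comparison gives $3n[b]\leq[e]$.

\emph{Step 2: a large tower.} Apply \ref{cuntz}(5) to $e$ and $r=(\frac14-p)_+$, with $N$ so large that $3n[R_{N+1}]\leq[y_N]$. Let $\kappa(t)=(2t-1)_+$ and $\lambda(t)=\min(1,(2-4t)_+)$. The $p^{(j)}$ commute, so we can define
\[ \rho_j=\kappa(p^{(j)})\,\lambda\Bigl(\max_{i<j}p^{(i)}\Bigr),\qquad\Phi(\xi)=\sum_{j=1}^N\rho_j\Psi(\xi)^{(j)}, \]
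where the empty maximum is $0$. The $\rho_j$ are pairwise orthogonal, because $\kappa\lambda=0$ and $\lambda$ is decreasing.

Let $D$ be the unital \cstar-algebra generated by the sets $\alpha_g(\psi(M_2))^{(j)}$ with $g\in S$ and $j\leq N$. The elements $\alpha_g(\psi(\eins))^{(j)}$ are central in $D$. Hence so are $\rho_j$ and $\alpha_s(\rho_j)$ for $s\in K$. In particular, $\Phi$ is c.p.c.~order zero. A maximum is $1$-Lipschitz for the supremum norm, however many terms it has, so $\alpha_s(\rho_j)=_{6/m}\rho_j$. In an irreducible representation of $D$, at most one $\rho_j$ and at most one $\alpha_s(\rho_j)$ are non-zero. Thus, for a contraction $\xi$, the element $\alpha_s(\Phi(\xi))-\Phi(s\cdot\xi)$, which equals
\[ \sum_j(\alpha_s(\rho_j)-\rho_j)\,\alpha_s(\Psi(\xi))^{(j)}+\sum_j\rho_j\bigl(\alpha_s(\Psi(\xi))-\Psi(s\cdot\xi)\bigr)^{(j)}, \]
has norm at most $13/m$.

Consider a point of the joint spectrum of the $p^{(j)}$. If all coordinates are below $\frac14$, then $R_{N+1}>0$ there. Otherwise let $j$ be the first index with $p^{(j)}\geq\frac14$. Then either $R_jb^{(j)}>0$, or $p^{(j)}=1$ and $\Phi(\eins)=1$. Comparing open supports, we get
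\[ 3n[\eins-\Phi(\eins)]\leq3n[R_{N+1}]+\sum_{j=1}^N3n[R_jb^{(j)}]\leq2[y_N]. \]
So $n[\eins-\Phi(\eins)]\leq[y_N]$ by \ref{cuntz}(1). Since $\rho_jR_je^{(j)}=R_je^{(j)}$, we also have $\Phi(e_{11})y_N=y_N$. Now \ref{cuntz}(3) provides $v_1,\dots,v_n$.

\emph{Step 3: invariance.} We now have an equivariant $\Phi$ and a sequence in $B$ satisfying $(\star\star)$, which we reindex as $(v_{i,a})_{i,a\in\IN}$. Let $S\fin G$ be a F{\o}lner set. In a copy commuting with the range of $\Phi$ and all $v_{i,a}$, take $f\geq0$ with pairwise orthogonal translates over $S$, and $u_1,\dots,u_k$ with $\sum_au_a^*fu_a=\eins$. The elements
\[ v_i'=\sum_{a=1}^kf^{1/2}u_av_{i,a} \]
satisfy $(\star\star)$. As $\Phi(\eins)$ and $\Phi(e_{11})$ are invariant, and the $\alpha_g(f)$ are orthogonal, so do the elements
\[ v_i''=|S|^{-1/2}\sum_{g\in S}\alpha_g(v_i'). \]
Orthogonality also gives $\|\alpha_s(v_i'')-v_i''\|\leq2\,(|sS\setminus S|/|S|)^{1/2}$ for $s\in G$. A last application of saturation makes these elements invariant.
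\end{proof}

\begin{lemma}[compare \cite{SWW}] \label{twocolours}
Let $h_k=\operatorname{diag}(\frac1k,\frac2k,\dots,1)\in M_k$. There are c.p.c.~order zero maps $\Lambda_0,\Lambda_1:M_k\to\CZ$ with $\Lambda_0(h_k)+\Lambda_1(h_k)=_{41/k}\eins$.
\end{lemma}
\begin{proof}
By \ref{Zfacts}, there is a c.p.c.~order zero map $\Lambda_0:M_k\to\CZ$ with $d_\tau(\eins-\Lambda_0(\eins))\leq1/k$. Put $a=\Lambda_0(h_k)$ and $b=\eins-a$. For $t\in[0,1]$, both $d_\tau((a-t)_+)$ and $d_\tau((b-t)_+)$ are within $2/k$ of $1-t$. So with $\delta=5/k$, strict comparison gives
\[ [(a-t-\delta)_+]\leq[(b-t)_+],\qquad[(b-t-\delta)_+]\leq[(a-t)_+]\qquad\text{for all}~t\geq0. \]
In stable rank one, these inequalities imply that the unitary orbits of $a$ and $b$ have distance at most $8\delta$, see \cite{CE} and \cite[Theorem 1]{RS}. Take $\Lambda_1=\ad u\circ\Lambda_0$ for a suitable unitary $u$.
\end{proof}

\begin{prop} \label{engine}
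Let $G$ be amenable and $A$ be $\CZ$-stable, and suppose that $\alpha$ has full wandering elements. Then $\alpha$ is cocycle conjugate to $\alpha\otimes\id_\CZ$, and $\dimrok(\alpha,H)\leq1$ for every subgroup $H$ of finite index.
\end{prop}
\begin{proof}
Take $\Phi$ and $v_i$ from \ref{tower}. By \ref{Zfacts}, the restriction of $\Phi$ to the constant functions, together with $v_1$, gives a unital $*$-homomorphism $Z_{2,3}\to B^G$. Taking commuting copies, we get a unital embedding of $\CZ$ into $B^G$. This proves the first claim.

Fix $k\in\IN$, and put $p=\Phi(\eins)$ and $v_0=(\eins-p)^{1/2}$. Since $pv_i=v_i$ for $i\geq1$, we have $v_i^*v_j=\delta_{ij}(\eins-p)$ for $0\leq i,j\leq k$. So $e_{ij}\mapsto v_iv_j^*$ is a c.p.c.~order zero map $M_{k+1}\to B^G$. It induces a unital $*$-homomorphism from
\[ E=\{f\in C([0,1],M_{k+1}): f(0)\in\IC\eins\} \]
to $B^G$, which sends the function $t\mapsto\eins-te_{00}$ to $p$.

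Consider the path $a(t)=(\eins-te_{00})\otimes h_k$ in $M_{k+1}\otimes M_k$. The eigenvalues of $a(0)$ are $\frac1k,\dots,1$, each with multiplicity $k+1$. We have $0\leq a(t)\leq a(0)$, and the difference has rank at most $k$. By interlacing, the ordered eigenvalues of $a(t)$ differ from those of $a(0)$ by at most $1/k$. After an arbitrarily small perturbation, the path has simple spectrum and is diagonalized by a continuous path of unitaries. Multiplying this path by the adjoint of its initial value, we get unitaries $U(t)$ with $U(0)=\eins$ and $U(t)^*a(t)U(t)=_{2/k}a(0)$. This path lies in $E\otimes M_k$, so it gives a unitary $U\in B^G\otimes M_k$ with
\[ U^*(p\otimes h_k)U=_{2/k}\eins\otimes h_k. \]
Hence $\phi(\xi)=U^*(\Phi(\xi\cdot\eins_2)\otimes h_k)U$ defines an equivariant c.p.c.~order zero map $\phi:C(G/H)\to D\otimes M_k$, for a separable, unital, invariant $D\subset B$, and $\phi(\eins)=_{2/k}\eins\otimes h_k$.

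Choose a unital copy of $\CZ$ in $B^G\cap D'$, and let $\Lambda_0,\Lambda_1$ from \ref{twocolours} take values in it. The maps
\[ \phi_l=(\id_D\otimes\Lambda_l)\circ\phi:C(G/H)\to B,\qquad l=0,1, \]
are equivariant and c.p.c.~order zero, and $\phi_0(\eins)+\phi_1(\eins)=_{45/k}\eins$. As $k$ was arbitrary, saturation gives $\dimrok(\alpha,H)\leq1$.
\end{proof}

The first of our two theorems needs no nuclearity.

\begin{theorem} \label{gap}
Let $G$ be a countable, amenable, residually finite group, and let $\alpha$ be an action of $G$ on a separable, $\CZ$-stable \cstar-algebra $A$. If $\dimrok(\alpha)<\infty$, then $\dimrok(\alpha)\leq1$ and $\alpha$ is cocycle conjugate to $\alpha\otimes\id_\CZ$. In particular, $A\rtimes_\alpha G$ is then $\CZ$-stable.
\end{theorem}
\begin{proof}
Combine \ref{finitedim} and \ref{engine}.
\end{proof}

\begin{theorem} \label{main}
Let $G$ be a countable, amenable, residually finite group, and let $\alpha$ be an action of $G$ on a separable, nuclear, $\CZ$-stable \cstar-algebra $A$. The following are equivalent:
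\begin{itemize}
\item[(1)] $\alpha$ is residually strongly outer.
\item[(2)] $\dimrok(\alpha)\leq1$.
\item[(3)] $\dimrok(\alpha)<\infty$.
\end{itemize}
Even without residual finiteness, {\rm (1)} implies that $\alpha$ is cocycle conjugate to $\alpha\otimes\id_\CZ$.
\end{theorem}
\begin{proof}
The implication (1)$\Rightarrow$(2) and the last sentence follow from \ref{wandering} and \ref{engine}, and (2)$\Rightarrow$(3) is trivial. Assume (3) and let $g\neq1$. As in \ref{finitedim}, there are finitely many $f_i\in B_+$ with $\sum_if_i=\eins$ and $f_i\alpha_g(f_i)=0$. For a positive contraction $e\in A$, the tuple $\xi=(ef_i^{1/2})_i$ in $A_\omega$ has both inner squares equal to $e^2$. It is orthogonal to $\alpha_g(\xi)$ for both inner products, and $\|[\xi,a]\|=\|[e,a]\|$ for $a\in A$. Taking $e$ from an approximate unit, lifting to $A$ and rescaling slightly, we see that $\alpha_g$ has property (O). Now (1) follows from \ref{necessary}.
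\end{proof}

In the absence of traces, only the ideal structure matters. This gives the non-simple form of the theorems in \cite{BEMSW, Ga1, Sz1}.

\begin{cor}
An action $\alpha$ of a countable, amenable, residually finite group on a separable, nuclear, $\CO_\infty$-absorbing \cstar-algebra $A$ has Rokhlin dimension at most $1$ if each $\alpha_g$, $g\neq1$, is properly outer on $A/I$ for every $\alpha_g$-invariant ideal $I\neq A$. Otherwise its Rokhlin dimension is infinite.
\end{cor}
\begin{proof}
Such an algebra is $\CZ$-stable and has no traceable factor representations. Apply \ref{main}.
\end{proof}

The next consequence replaces the bound $2$ in \cite[Theorem A]{GHV} by $1$, and drops the hypotheses there on ideals, units and traces.

\begin{cor} \label{stabilized}
Let $\alpha$ be a residually strongly outer action of a countable, amenable, residually finite group on a separable, nuclear \cstar-algebra. Then $\dimrok(\alpha\otimes\id_\CZ)\leq1$.
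\end{cor}
\begin{proof}
Property (O) passes from $\alpha_g$ to $\alpha_g\otimes\id_\CZ$. So $\alpha\otimes\id_\CZ$ is residually strongly outer by \ref{sufficient} and \ref{necessary}, and \ref{main} applies.
\end{proof}

For example, \ref{stabilized} covers every free action of such a group on a compact metrizable space, whatever its dimension.

\begin{rem}
The bound in \ref{gap} and \ref{main} cannot be lowered: as $\CZ$ has no non-trivial projections, no action of a non-trivial residually finite group on $\CZ$ has Rokhlin dimension zero. The assumption of $\CZ$-stability cannot be omitted, since the antipodal action on $C(S^n)$ has Rokhlin dimension $n$ by the Borsuk--Ulam theorem. Nor can amenability be omitted from \ref{main}. The Bernoulli shift of the free group $\mathbb F_2$ on $\bigotimes_{\mathbb F_2}\CZ$ is strongly outer, and its restriction to a normal subgroup $H$ of index two has spectral gap. So $H$-invariant central sequences are scalar in the trace norm. The two levels of any tower for $H$ are orthogonal and have the same trace, which must therefore be zero. Hence the Rokhlin dimension is infinite.
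\end{rem}

\begin{question}
Does \ref{main} extend to amenable actions of residually finite groups that are not themselves amenable? Only \ref{tower} would need a new proof.
\end{question}

\end{document}
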